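\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,mathrsfs,enumitem}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}
\setlist[enumerate]{label=$(\arabic*)$}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{claim}[thm]{Claim}
\newtheorem{step}{Step}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\mP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cH}{\mathcal{H}}
\DeclareMathOperator{\Bs}{Bs}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\rk}{rk}
\newcommand{\hvol}{\widehat{\vol}}

\title[Dimension-free boundedness of K-semistable limits]{The delta invariant and dimension-free boundedness of K-semistable limits of Fano manifolds}
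\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the K-semistable limits of Fano hypersurfaces of a fixed degree have bounded complexity, uniformly in the dimension. Each limit has bounded codimension in a weighted projective space whose weights are bounded and, with boundedly many exceptions, equal to $1$. It is defined there by boundedly many equations of bounded degree. The same holds for limits of arbitrary Fano manifolds of fixed coindex. These results follow from a criterion for klt Fano varieties which involves the delta invariant. We also show that K-semistability of a pair $(\mP^n,\Delta)$ with $\Delta$ of bounded degree can be tested in a Veronese embedding whose degree is bounded independently of $n$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Donaldson and Sun \cite{DS14} proved that the Gromov--Hausdorff limits of $n$-dimensional K\"ahler--Einstein Fano manifolds are projective varieties, embedded by a power of the anticanonical sheaf which depends only on $n$. On the algebraic side, Jiang \cite{Jia20} showed that K-semistable Fano varieties of fixed dimension and volume form a bounded family. This is the first step in the construction of K-moduli spaces.

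It is much harder to say which varieties occur in a given K-moduli space. For hypersurfaces of degree $d\ge3$ in $\mP^{n+1}$, this is Problem~7 in the list of Xu and Zhuang \cite{XZ26a}. For cubics of dimension at most four, every K-semistable limit is again a cubic \cite{OSS16,LX19,Liu22}. For $d\ge4$, new varieties appear. Examples of such limits were found for quartic threefolds in \cite{ACKLP}, and in weighted projective spaces attached to Markov triples in \cite[Proposition 6.12]{DLT26}. See also Example \ref{ex-cyclic}.

The bounds in \cite{DS14,Jia20} depend on the dimension. They leave open the possibility that, for fixed $d$, the limits need more and more additional generators and equations as $n$ grows. Our first main result rules this out, and it applies to all Fano manifolds of fixed coindex.

For an ample $\Q$-Cartier Weil divisor $H$ on a normal projective variety $X$ of dimension $n$, put $R(X,H)\coloneqq\bigoplus_{j\ge0}H^0(X,\cO_X(jH))$. We say that $(X,H)$ has \emph{complexity at most $M$} if the following statements hold.
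\begin{enumerate}[label=$(\mathrm{B}\arabic*)$]
\item\label{B1} $\dim\Bs|H|\le M$, and $\ell H$ is a very ample Cartier divisor for some positive integer $\ell\le M$.
\item\label{B2} The ring $R(X,H)$ has a homogeneous presentation with at most $n+M$ generators and at most $M$ relations, all of degree at most $M$. At most $M$ of the generators have degree greater than $1$.
\item\label{B3} If $n>M$ and $X$ is a local complete intersection outside a closed subset of codimension greater than $M$, then $R(X,H)$ is a complete intersection ring. In particular, $X$ is then a weighted complete intersection.
\end{enumerate}

\begin{thm}[{=Theorem \ref{thm-limit}}]
\label{thm-main-limit}
For every integer $\kappa\ge0$, there is a constant $M=M(\kappa)$ with the following property. Let $X$ be a K-semistable Fano variety of dimension $n\ge M$ which is a $\Q$-Gorenstein limit of Fano manifolds $X_t$ with
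\[
-K_{X_t}\sim(n+1-\kappa)H_t
\]
for Cartier divisors $H_t$. Then $H_t$ specializes to an ample $\Q$-Cartier Weil divisor $H$ on $X$, and $(X,H)$ has complexity at most $M$.

In particular, this applies to all K-semistable limits of smooth complete intersections of multidegree $(d_1,\ldots,d_c)$, with $\kappa=\sum(d_i-1)$.
\end{thm}

Thus, in all large dimensions at once, the limits are obtained from a finite list of systems of equations by substituting forms for the coefficients (Remark \ref{rem-format}). We stress that Theorem \ref{thm-main-limit} settles only this finiteness part of \cite[Problem 7]{XZ26a}. It does not determine which varieties in the list are K-polystable, and our constant $M$ is too large for an explicit enumeration.

We deduce Theorem \ref{thm-main-limit} from the following criterion, in which $X$ need not be K-semistable or smoothable.

\begin{thm}[{=Theorem \ref{thm-delta}}]
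\label{thm-main-delta}
For every integer $C\ge1$, there is a constant $M=M(C)$ with the following property. Let $X$ be a klt Fano variety of dimension $n\ge2C$, and let $H$ be a Weil divisor with $-K_X\sim_\Q rH$ and $r>0$. Put $\delta'(X)\coloneqq\min\{1,\delta(X)\}$. If
\begin{equation}
\label{eq-hyp}
\delta'(X)\,r\ge n+1-C,\qquad h^0(X,H)\ge n+1-C,\qquad H^n\ge\frac1C,
\end{equation}
then $(X,H)$ has complexity at most $M$.
\end{thm}

None of the three conditions in \eqref{eq-hyp} can be omitted; see Subsection \ref{subsec-examples}.

Let us outline the proof. As in \cite{SS17,LX19}, local volumes bound the Cartier index of $H$. The main point is to bound the dimension of $\Bs|H|$. For Cartier divisors, Fujita's theory of the $\Delta$-genus \cite{Fuj90} gives such a bound, but our $H$ is only a Weil divisor. We use the delta invariant in two further ways instead. First, the slope estimate for the canonical extension sheaf \cite{Tia92,XZ26b,HI26} shows that the general fiber of the map given by $|H|$ has bounded dimension. Second, each additional dimension of the base locus increases the expected vanishing orders by a definite amount, and the delta invariant bounds the total increase. Once the base locus has bounded dimension, Koll\'ar's method \cite{Kol93} gives a free multiple of $H$ which does not depend on $n$.

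In Section \ref{sec-test}, we apply Theorem \ref{thm-main-delta} to optimal degenerations.

\begin{thm}[{=Theorem \ref{thm-test}}]
\label{thm-main-test}
For every integer $d\ge1$, there is a constant $M=M(d)$ with the following property. Let $(\mP^n,\Delta)$ be a klt pair with $\deg\Delta\le d$ and $n\ge2d+2$. If it is not K-semistable, then it is destabilized by the test configuration of a one-parameter subgroup of $\operatorname{GL}(H^0(\mP^n,\cO(\ell)))$ for some $\ell\le M$.
\end{thm}

By Remark \ref{rem-hypersurface}, this gives a test of bounded degree for the K-semistability of every klt hypersurface of degree $d$ and large dimension.

\medskip
\noindent{\bfseries Notation and conventions.}
We work over $\C$ and follow the terminology of \cite{KM98}. A Weil divisor has integer coefficients, and a boundary is an effective $\Q$-divisor. For a Weil divisor $H$, the base locus $\Bs|H|$ is the intersection of the supports of all members of $|H|$. We put $\dim\varnothing=-1$.

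\section{Preliminaries}

Throughout this section, $X$ is a klt Fano variety of dimension $n\ge2$, and $H$ is a Weil divisor with $-K_X\sim_\Q rH$ and $r>0$. In particular, $H$ is $\Q$-Cartier and ample.

\subsection{The delta invariant and local volumes}

For a prime divisor $E$ on a resolution $\pi\colon Y\to X$, let $A_X(E)$ be its log discrepancy, and put
\[
S_H(E)\coloneqq\frac1{H^n}\int_0^\infty\vol(\pi^*H-tE)\,dt.
\]
By \cite{BJ20}, the delta invariant satisfies
\begin{equation}
\label{eq-delta}
\delta(X)\,r=\inf_E\frac{A_X(E)}{S_H(E)},
\end{equation}
and $X$ is K-semistable if and only if $\delta(X)\ge1$. We write $\hvol(x,X)$ for the normalized volume of a closed point $x\in X$.

\begin{thm}[{\cite[Theorem D]{BJ20}, \cite[Theorem 1.6]{LX19}, \cite[Theorem 1.3]{XZ21}}]
\label{thm-volume}
For every closed point $x\in X$,
\[
\Big(\frac{n}{n+1}\Big)^n\delta(X)^n(-K_X)^n\le\hvol(x,X)\le n^n.
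\]
Moreover, the Cartier index at $x$ of a $\Q$-Cartier Weil divisor is at most $n^n/\hvol(x,X)$.
\end{thm}

The last assertion is the finite degree formula of \cite{XZ21} for the index one cover, combined with the upper bound $n^n$ on that cover.

\subsection{The canonical extension sheaf and orders of vanishing}

The canonical extension sheaf $\mathscr V$ is the extension
\[
0\longrightarrow\cO_X\longrightarrow\mathscr V\longrightarrow\mathcal T_X\longrightarrow0
\]
defined by $c_1(X)$. The following estimate goes back to Tian \cite{Tia92} in the smooth case.

\begin{thm}[{\cite[Lemma 5.9]{XZ26b}, \cite[Theorem 3.1]{HI26}}]
\label{thm-slope}
Every torsion-free quotient $\mathcal Q$ of $\mathscr V$ satisfies
\[
c_1(\mathcal Q)\cdot H^{n-1}\ge\frac{\delta'(X)\,r}{n+1}\,(\rk\mathcal Q)\,H^n.
\]
\end{thm}

We use it through the next lemma. The passage from slopes to jets is due to Ran and Clemens \cite{RC00}; see also \cite{LyZ26} for K-semistable Fano manifolds.

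\begin{lem}
\label{lem-jets}
Let $V\subset H^0(X,jH)$ be a subspace. Let $V_i\subset V$ consist of the sections vanishing to order at least $i$ at a fixed general point, and put $\rho_i\coloneqq\dim V_i/V_{i+1}$. Then
\[
\sum_{i\ge0}i\rho_i\le\frac{j(n+1)}{\delta'(X)\,r}\dim V.
\]
\end{lem}

\begin{proof}
Put $\tau\coloneqq\delta'(X)r/(n+1)$. On the smooth locus $X_{\mathrm{reg}}$, let $\mathcal K_i$ be the kernel of the map from $\mathcal K_0\coloneqq V\otimes\cO$ to the sheaf of $(i-1)$-jets of $\cO(jH)$. Then $\mathcal K_i=0$ for $i\gg0$, and $\mathcal K_i/\mathcal K_{i+1}$ is a subsheaf of rank $\rho_i$ of $\operatorname{Sym}^i\Omega^1\otimes\cO(jH)$.

Let $\Gamma\subset X_{\mathrm{reg}}$ be a general complete intersection curve for a sufficiently large and divisible multiple of $H$. Every quotient of $\mathcal T_X$ is a quotient of $\mathscr V$. Hence Theorem \ref{thm-slope} and the Mehta--Ramanathan restriction theorem give $\mu^{\max}(\Omega^1|_\Gamma)\le-\tau\,H\cdot\Gamma$. In characteristic zero, this implies $\mu^{\max}(\operatorname{Sym}^i\Omega^1|_\Gamma)\le-i\tau\,H\cdot\Gamma$. Therefore
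\[
0=\sum_i\deg(\mathcal K_i/\mathcal K_{i+1})|_\Gamma\le\sum_i\rho_i\,(j-i\tau)\,H\cdot\Gamma,
\]
which is the assertion.
\end{proof}

\subsection{Linear systems of Weil divisors}
\label{subsec-linear}

Assume that $|H|\ne\varnothing$, and fix $\ell\ge1$ such that $\ell H$ is Cartier. Take a resolution $\pi\colon Y\to X$ on which the maps given by $|H|$ and $|\ell H|$ become morphisms. Write
\begin{equation}
\label{eq-resolution}
K_Y+\Delta_Y=\pi^*K_X,\qquad \pi^*H\sim_\Q N+F,\qquad \ell\pi^*H\sim N'+G.
\end{equation}
Here $N$ and $N'$ are the moving parts, which are base point free Cartier divisors. The fixed parts $F$ and $G$ are effective, and $F$ may have rational coefficients. We choose $\pi$ so that $F$, $G$ and the exceptional locus together have simple normal crossings. Since $N$ and $N'$ are free,
\[
\pi(\Supp F)=\Bs|H|\ \supset\ \Bs|\ell H|=\pi(\Supp G).
\]

\begin{lem}
\label{lem-codim}
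Let $\lambda,t\ge0$ be rational numbers, and let $Z\subset\Bs|H|$ be an irreducible closed subset. If $t>0$, assume also that $Z\subset\Bs|\ell H|$. Suppose that every component of $\Delta_Y+\lambda F+tG$ whose image contains $Z$ has coefficient less than $1$. Then $\lambda+t\le\operatorname{codim}_XZ$.
\end{lem}

\begin{proof}
Take $k\gg0$ general members $D_i\in|H|$ and $D_i'\in|\ell H|$. By Bertini's theorem, the pair $\big(X,\frac\lambda k\sum D_i+\frac tk\sum D'_i\big)$ is klt at the generic point of $Z$. Cutting by general very ample divisors, we may assume that $Z$ is a point. By \cite[Theorem 18.22]{K+92}, if $(X,\sum b_iB_i)$ is log canonical at a point contained in all the effective Weil divisors $B_i$, and $K_X$ and the $B_i$ are $\Q$-Cartier, then $\sum b_i\le\dim X$. This proves the lemma.
\end{proof}

\section{Dimension-free boundedness for klt Fano varieties}

\subsection{Proof of Theorem \ref{thm-main-delta}}

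\begin{thm}[{=Theorem \ref{thm-main-delta}}]
\label{thm-delta}
Let $C\ge1$ be an integer. Let $X$ be a klt Fano variety of dimension $n\ge2C$, and let $H$ be a Weil divisor with $-K_X\sim_\Q rH$ and $r>0$. If \eqref{eq-hyp} holds, then $(X,H)$ has complexity at most $M$, where $M$ depends only on $C$.
\end{thm}

\begin{proof}
The proof consists of six steps. A number is called \emph{bounded} if it has an upper bound depending only on $C$. Note that $r\ge n+1-C$ by \eqref{eq-hyp}.

\begin{step}[The degree and the Cartier index of $H$]
We have $1-s\ge4^{-s}$ for $0\le s\le\frac12$. Thus Theorem \ref{thm-volume} gives, for every closed point $x\in X$,
\[
1\ge\frac{\hvol(x,X)}{n^n}\ge\Big(1-\frac C{n+1}\Big)^nH^n\ge4^{-C}H^n\ge\frac1{4^CC}.
\]
It follows that
\begin{equation}
\label{eq-index}
H^n\le4^C,\qquad\text{and}\qquad qH\text{ is Cartier for }q\coloneqq(4^CC)!.
\end{equation}
\end{step}

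\begin{step}[The image of the map given by $|H|$]
Let $w$ be the dimension of this image. Choose a subspace $V\subset H^0(X,H)$ of dimension $n+1-C$, and use the notation of Lemma \ref{lem-jets}. We have $\rho_0=1$. The number $\rho_1$ is the rank of the map given by $V$ at a general point, so $\rho_1\le w$. By Lemma \ref{lem-jets} and \eqref{eq-hyp},
\[
\rho_1+2(n-C-\rho_1)\le\sum_ii\rho_i\le n+1.
\]
Hence
\begin{equation}
\label{eq-image}
n-w\le2C+1.
\end{equation}
\end{step}

\begin{step}[The dimension of the base locus]
\label{step-base}
Put
\[
\varepsilon\coloneqq4^{-C}q^{-(2C+1)}\qquad\text{and}\qquad b_0\coloneqq2C+2C/\varepsilon.
\]
Suppose that $\Bs|H|\ne\varnothing$. In the notation of \eqref{eq-resolution}, let $\lambda_0>0$ be the minimum of $A_X(E)/\ord_EF$ over the components $E$ of $F$.

\begin{claim}
\label{claim-base}
We have $\dim\Bs|H|\le b_0$ and $\lambda_0\ge n-b_0-C$.
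\end{claim}

\begin{proof}[Proof of Claim \ref{claim-base}]
Let $h\coloneqq n-\dim\Bs|H|$, and put
\[
e_i\coloneqq\frac{N^i\cdot(\pi^*H)^{n-i}}{H^n}\qquad(0\le i\le n).
\]
Since $N$ and $\pi^*H$ are nef, we have $e_i\ge0$, and for $i\ge1$,
\[
(e_{i-1}-e_i)H^n=F\cdot N^{i-1}\cdot(\pi^*H)^{n-i}\ge0.
\]
The right-hand side vanishes for $i<h$, because $\dim\pi(\Supp F)=n-h$. Thus $e_i=1$ for $i<h$. As $e_i=0$ for $i>w$, we obtain $h\le w+1$.

The intersection of $w$ general members of $|N|$ is nonempty, and none of its components lies in the exceptional locus. So $N^w\cdot(q\pi^*H)^{n-w}$ is a positive integer. By \eqref{eq-index} and \eqref{eq-image}, this gives $e_w\ge\varepsilon$. Consequently,
\begin{equation}
\label{eq-sum}
\sum_{i=0}^ne_i\ge h+(w+1-h)\varepsilon.
\end{equation}

Let $E$ be a component of $F$ with coefficient $a$. For $0\le s\le1$, we have $saE\le sF$, and $\pi^*H-sF\equiv(1-s)\pi^*H+sN$ is nef. Therefore
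\[
S_H(E)\ge\frac a{H^n}\int_0^1\big((1-s)\pi^*H+sN\big)^n\,ds=\frac a{n+1}\sum_{i=0}^ne_i.
\]
By \eqref{eq-delta} and \eqref{eq-hyp}, we have $A_X(E)\ge(n+1-C)S_H(E)$. On the other hand, Lemma \ref{lem-codim} with $t=0$ shows that $\lambda_0\le h$. Together with \eqref{eq-sum}, these give
\begin{equation}
\label{eq-key}
\Big(1-\frac C{n+1}\Big)\big(h+(w+1-h)\varepsilon\big)\le\lambda_0\le h.
\end{equation}
Thus $(w+1-h)\varepsilon\le hC/(n+1-C)\le2C$. Adding \eqref{eq-image}, we find
\[
n-h=(n-w-1)+(w+1-h)\le b_0.
\]
Finally, \eqref{eq-key} gives $\lambda_0\ge h-C\ge n-b_0-C$.
\end{proof}
\end{step}

\begin{step}[A bounded multiple of $H$ is free]
\label{step-free}
We follow Koll\'ar's proof of effective base point freeness \cite{Kol93}. The difference is that almost all of the singularity is supplied by $|H|$ itself, and the cost of this is absorbed by $-K_X$. Put
\[
T\coloneqq b_0+C+1\qquad\text{and}\qquad\lambda\coloneqq\max\{0,n-T\}.
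\]
Then $n-\lambda\le T$ and $r-\lambda\ge1$. If $\Bs|H|\ne\varnothing$, then $\lambda<\lambda_0$ by Claim \ref{claim-base}.

\begin{claim}
\label{claim-free}
Let $\ell$ be a positive multiple of $q$ with $\Bs|\ell H|\ne\varnothing$, and let $\ell'\coloneqq(T+b_0)!\,\ell$. Then $\dim\Bs|\ell'H|<\dim\Bs|\ell H|$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim-free}]
Let $Z$ be an irreducible component of $\Bs|\ell H|$. By Claim \ref{claim-base}, $\dim Z\le b_0$. It suffices to find an integer $i\in[T,T+b_0]$ such that $Z\not\subset\Bs|i\ell H|$.

We use \eqref{eq-resolution}, and choose $\pi$ so that some effective exceptional divisor is $\pi$-antiample. Let $P$ be a small multiple of this divisor, plus a still smaller general positive rational combination of the components of $G$. Put
\[
D_t\coloneqq\Delta_Y+\lambda F+tG+P\qquad(t\ge0).
\]
We may assume that $\pi^*H-P$ is ample. Since $\lambda<\lambda_0$, we may also assume that $-\lfloor D_0\rfloor$ is effective; it is exceptional. By the generality of $P$, for each $t\in[0,T]$, at most one component of $G$ has an integer coefficient in $D_t$.

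Let $t_0>0$ be the smallest number such that some prime divisor $E$ with $\pi(E)\supset Z$ has coefficient $1$ in $D_{t_0}$. Then $E$ is a component of $G$, and hence $\pi(E)=Z$. Lemma \ref{lem-codim} gives $t_0\le n-\lambda\le T$. Thus, for a rational number $t_1$ slightly smaller than $t_0$,
\[
\lfloor D_{t_0}\rfloor=\lfloor D_{t_1}\rfloor+E\qquad\text{and}\qquad\ord_E\lfloor D_{t_1}\rfloor=0.
\]
For an integer $i\ge T$ and $t\in\{t_0,t_1\}$, the $\Q$-divisor
\[
i\ell\pi^*H-D_t-K_Y\equiv\big((i-t)\ell+r-\lambda\big)\pi^*H-P+\lambda N+tN'
\]
is ample. Put $L_i\coloneqq i\ell\pi^*H-\lfloor D_{t_1}\rfloor$. By the Kawamata--Viehweg vanishing theorem, both $L_i$ and $L_i-E$ have no higher cohomology for $i\ge T$. Hence the restriction map
\begin{equation}
\label{eq-restriction}
H^0(Y,L_i)\longrightarrow H^0(E,L_i|_E)
\end{equation}
is surjective, and $h^0(E,L_i|_E)=\chi(E,L_i|_E)$ for $i\ge T$. This Euler characteristic is a polynomial in $i$ of degree at most $\dim Z\le b_0$, since $\pi(E)=Z$.

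Now $\mathcal I\coloneqq\pi_*\cO_Y(-\lfloor D_{t_1}\rfloor)\subset\pi_*\cO_Y(-\lfloor D_0\rfloor)=\cO_X$ is an ideal sheaf, and it is trivial at the generic point of $Z$. We have $H^0(Y,L_i)=H^0(X,\mathcal I(i\ell H))$. As $\ord_E\lfloor D_{t_1}\rfloor=0$, the kernel of \eqref{eq-restriction} consists exactly of the sections which vanish on $Z$. For $i\gg0$, some section does not vanish on $Z$, so the polynomial above is not zero. It is therefore nonzero at one of the $b_0+1$ integers in $[T,T+b_0]$. For this $i$, we have $Z\not\subset\Bs|i\ell H|$.
\end{proof}

Starting from $q$ and applying Claim \ref{claim-free} at most $b_0+1$ times, we conclude that $|\ell H|$ is free for the bounded integer $\ell\coloneqq q\big((T+b_0)!\big)^{b_0+1}$.
\end{step}

\begin{step}[Proof of \ref{B1} and \ref{B2}]
\label{step-ring}
Put $R\coloneqq R(X,H)$. Kawamata--Viehweg vanishing for $\Q$-Cartier Weil divisors \cite[Theorem 1-2-5]{KMM87} gives $H^i(X,jH)=0$ for $i>0$ and $j>-r$. The sheaves $\cO_X(jH)$ are Cohen--Macaulay by \cite[Corollary 5.25]{KM98}. So Serre duality and the same vanishing theorem give $H^i(X,jH)=0$ for $i<n$ and $j<0$. The ring $R$ is normal, and its local cohomology satisfies
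\[
H^{i+1}_{R_+}(R)=\bigoplus_{j\in\Z}H^i(X,jH)\qquad(i\ge1).
\]
Thus $R$ is Cohen--Macaulay, and $H^{n+1}_{R_+}(R)$ vanishes in degrees greater than $-r$.

Let $b\coloneqq\min\{b_0+1,n+1\}$. Choose general elements $x_1,\ldots,x_{n+1-b}\in R_1$. Their common zero locus in $X$ has dimension $b-1$, because $\dim\Bs|H|\le b-1$. By Step \ref{step-free}, general elements $y_1,\ldots,y_b\in R_\ell$ complete them to a system of parameters. Hence $R$ is a free module over the polynomial ring
\[
A\coloneqq\C[x_1,\ldots,x_{n+1-b},y_1,\ldots,y_b].
\]
Comparing Hilbert series, we see that its rank is $s\coloneqq\ell^bH^n$, which is bounded by \eqref{eq-index}. Let $z_0=1,z_1,\ldots,z_{s-1}$ be a homogeneous basis. The top degree of $H^{n+1}_{R_+}(R)$ is $\max_i\deg z_i-(n+1-b)-b\ell$, and this is at most $-r$. Therefore
\[
\deg z_i\le b\ell+C\qquad\text{for all }i.
\]
As an $A$-algebra, $R$ is presented by its multiplication table
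\begin{equation}
\label{eq-table}
z_iz_j=\sum_{k=0}^{s-1}c_{ij}^k\,z_k\qquad(1\le i\le j\le s-1),
\end{equation}
where $c_{ij}^k\in A$ is homogeneous of degree $\deg z_i+\deg z_j-\deg z_k$. This proves \ref{B2}.

Let $a$ be a bounded integer which is at least the degree of every generator. Any monomial in the generators of degree at least $a\cdot a!$ has a factor of degree exactly $a!$. Indeed, the generators of some one degree contribute at least $a!$ to its degree. By removing such factors $a$ at a time, we see that $\bigoplus_jR_{j\cdot a\cdot a!}$ is generated by $R_{a\cdot a!}$. Thus $(a\cdot a!)H$ is a very ample Cartier divisor. Together with Claim \ref{claim-base}, this proves \ref{B1}.
\end{step}

\begin{step}[Proof of \ref{B3}]
This step is close to the proofs of Hartshorne's conjecture in bounded degree; cf.\ \cite{ESS21}. Assume that $n+1>s^3+b$ and that $R$ is not a complete intersection ring. Then the Artinian local ring $\overline R\coloneqq R/A_+R$ is not a complete intersection either.

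Let $\Sigma\subset\Spec A$ be the common zero locus of those $c_{ij}^k$ which have positive degree. It contains the origin, so $\dim\Sigma\ge n+1-s^3$. At a closed point $p\in\Sigma$, every $c_{ij}^k$ takes the same value as at the origin. By \eqref{eq-table}, the fiber of $\Spec R\to\Spec A$ over $p$ is thus isomorphic to $\Spec\overline R$. This fiber is cut out by a regular sequence. Hence $\Spec R$ is not a local complete intersection at any point over $\Sigma$.

Since $\dim\Sigma>b$, some $x_i$ does not vanish identically on a component of $\Sigma$ of maximal dimension. As $x_i$ has degree $1$, the open set $\{x_i\ne0\}\subset\Spec R$ is the product of $\mathbb G_m$ and an open subset of $X$. Therefore $X$ fails to be a local complete intersection along a subset of codimension at most $s^3$. This proves \ref{B3}.
\end{step}

All the constants above depend only on $C$, so the proof is complete.
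\end{proof}

\begin{rem}
\label{rem-format}
There are only finitely many possibilities for $b$, $s$ and the degrees of the $z_i$ in Step \ref{step-ring}. If we regard the $c_{ij}^k$ as indeterminates, then \eqref{eq-table} is one of finitely many systems of equations, independent of $n$. The ring $R(X,H)$ is recovered by substituting forms in the $x_i$ and $y_j$ for these indeterminates. In particular, $X$ admits a finite morphism of bounded degree onto $\mP(1^{n+1-b},\ell^b)$.
\end{rem}

\subsection{Examples and necessity of the assumptions}
\label{subsec-examples}

In the first three examples, two of the conditions in \eqref{eq-hyp} hold with a fixed $C$, but the complexity is unbounded.

\begin{ex}
Let $2\le e\le n$, and let $g(x_0,\ldots,x_n)$ define a smooth hypersurface of degree $e$ in $\mP^n$. The cone $X\coloneqq\{g=0\}\subset\mP(1^{n+1},e)$ is a klt Fano variety. If $y$ denotes the last coordinate, the family $\{g=ty\}$ exhibits $X$ as a limit of $\mP^n$. For $H=\cO_X(1)$, we have $r=h^0(X,H)=n+1$ and $H^n=1$. However, $H$ has Cartier index $e$ at the vertex. Thus the delta invariant cannot be removed from \eqref{eq-hyp}, and K-semistability cannot be removed from Theorem \ref{thm-main-limit}.
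\end{ex}

\begin{ex}
Let $n=2a-1$ with $a\ge2$. Let $X$ be the quotient of $\mP^n$ by the involution which changes the signs of $a$ coordinates, and let $H$ be the divisor of an invariant coordinate. The quotient map is quasi-\'etale, so $X$ is K-semistable, $r=n+1$ and $H^n=\frac12$. The ring $R(X,H)$ is the ring of invariants, which needs $a+\binom{a+1}2$ generators. Here $h^0(X,H)=a$, and the second condition in \eqref{eq-hyp} fails.
\end{ex}

\begin{ex}
Let $X\coloneqq\mP(1^n,p)$ and $H=\cO_X(1)$. Then $r=n+p$, and $\delta(X)=\frac{n+1}{n+p}$ by \cite[Corollary 7.16]{BJ20}. Hence $\delta'(X)r=n+1$ and $h^0(X,H)\ge n$. On the other hand, $H^n=1/p$, and $H$ has Cartier index $p$.
\end{ex}

\begin{ex}
\label{ex-cyclic}
Let $e$ be a divisor of $d$ with $1<e<d\le n+1$, and let
\[
X\coloneqq\{g_e(x)=f_d(x,y)=0\}\subset\mP(1^{n+2},e)
\]
be general among the complete intersections of this form. It is a limit of hypersurfaces of degree $d$ by means of the family $\{g_e=ty,\ f_d=0\}$. When it is K-semistable, for example when $e=2$ (cf.\ \cite{CDG26}), it is covered by Theorem \ref{thm-main-limit}. Its section ring needs a generator of degree $e$. So generators of degree greater than $1$ must be allowed in \ref{B2}, even for smooth limits.
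\end{ex}

\subsection{K-semistable limits}

We say that a klt Fano variety $X$ is a \emph{$\Q$-Gorenstein limit} of Fano manifolds $X_t$ if it is the central fiber of a flat projective family $\cX\to B$ over a smooth pointed curve, where $K_\cX$ is $\Q$-Cartier and the other fibers are the $X_t$. The following lemma is standard; cf.\ \cite{LX19}.

\begin{lem}
\label{lem-limit}
In this situation, assume that $-K_{X_t}\sim rH_t$ for a positive integer $r$ and Cartier divisors $H_t$. Then $H_t$ specializes to a Weil divisor $H$ on $X$ such that $-K_X\sim rH$, $H^n=H_t^n$ and $h^0(X,jH)=h^0(X_t,jH_t)$ for all $j\ge0$.
\end{lem}

\begin{proof}
After a finite base change and shrinking $B$, the divisors $H_t$ come from a divisor on $\cX\setminus X$. Let $\cH$ be its closure. The fibers are integral, so after shrinking $B$ again we have $-K_\cX\sim r\cH$. In particular, $\cH$ is $\Q$-Cartier. Put $H\coloneqq\cH|_X$.

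By inversion of adjunction, $\cX$ is klt. Hence $\cO_\cX(j\cH)$ is Cohen--Macaulay by \cite[Corollary 5.25]{KM98}. Its restriction to $X$ is Cohen--Macaulay and agrees with $\cO_X(jH)$ on $X_{\mathrm{reg}}$, so it equals $\cO_X(jH)$. The assertions now follow from flatness and Kawamata--Viehweg vanishing on the fibers.
\end{proof}

For complete intersections, $h^0(X_t,H_t)\ge n+1$ is clear. For other Fano manifolds, we need the following estimate.

\begin{lem}
\label{lem-sections}
For every $\kappa\ge0$, there is a constant $C_0$ with the following property. If $X$ is a K-semistable Fano manifold of dimension $n\ge C_0$ with $-K_X\sim(n+1-\kappa)H$ for a Cartier divisor $H$, then $h^0(X,H)\ge n+1-C_0$.
\end{lem}

\begin{proof}
We may assume that $n\ge2\kappa$. Put $r\coloneqq n+1-\kappa$. By Kodaira vanishing, the polynomial $\chi(X,jH)$ equals $h^0(X,jH)$ for $j\ge0$ and vanishes at $j=-1,\ldots,-(n-\kappa)$. Hence there are rational numbers $h_0=1,h_1,\ldots,h_\kappa$ such that
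\begin{equation}
\label{eq-hilbert}
h^0(X,jH)=\sum_{i=0}^\kappa h_i\binom{n+j-i}n\qquad(j\ge0).
\end{equation}
In particular, $h^0(X,H)=n+1+h_1$, where $h_1=0$ if $\kappa=0$. It suffices to bound the $|h_i|$.

Apply Lemma \ref{lem-jets} to $V=H^0(X,jH)$. The number $\rho_i$ is at most the number of monomials of degree $i$ in $n$ variables. There are $\binom{n+p}n$ monomials of degree at most $p$, and their average degree is $pn/(n+1)$. Thus
\[
h^0(X,jH)\le\binom{n+p}n\qquad\text{whenever}\qquad\frac{pn}{n+1}\ge\frac{j(n+1)}r.
\]
Take $j=an$ with $a\in\{1,\ldots,\kappa+1\}$. Then
\[
\frac{j(n+1)^2}{rn}-j=\frac{a(n+1+\kappa n)}r\le2(\kappa+1)^2,
\]
so we may take $p=j+2(\kappa+1)^2$. Since $j\ge n$, we have $\binom{n+p}n\le2^{p-j}\binom{n+j}n$. Dividing \eqref{eq-hilbert} by $\binom{n+j}n$, we obtain
\[
0\le\sum_{i=0}^\kappa h_i\,\frac{\binom{n+an-i}n}{\binom{n+an}n}\le4^{(\kappa+1)^2}\qquad(a=1,\ldots,\kappa+1).
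\]
As $n\to\infty$, the matrix of this system converges to the Vandermonde matrix with entries $\big(\frac a{a+1}\big)^i$, which is invertible. Hence the $|h_i|$ are bounded in terms of $\kappa$ for all large $n$.
\end{proof}

\begin{thm}[{=Theorem \ref{thm-main-limit}}]
\label{thm-limit}
For every $\kappa\ge0$, there is a constant $M$ with the following property. If a K-semistable Fano variety $X$ of dimension $n\ge M$ is a $\Q$-Gorenstein limit of Fano manifolds $X_t$ with $-K_{X_t}\sim(n+1-\kappa)H_t$, then $(X,H)$ has complexity at most $M$, where $H$ is given by Lemma \ref{lem-limit}.
\end{thm}

\begin{proof}
K-semistability is open in $\Q$-Gorenstein families \cite{BLX22}. So a general $X_t$ is K-semistable, and Lemma \ref{lem-sections} applies to it when $n\ge C_0$. By Lemma \ref{lem-limit},
\[
\delta'(X)\,r=n+1-\kappa,\qquad h^0(X,H)\ge n+1-C_0,\qquad H^n\ge1.
\]
We conclude by Theorem \ref{thm-delta}, with any integer $C\ge\max\{1,\kappa,C_0\}$.
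\end{proof}

\section{Application to test configurations}
\label{sec-test}

For a klt log Fano pair, the delta invariant is defined as in \eqref{eq-delta}, using the log discrepancies and the anticanonical class of the pair. We recall the existence of optimal degenerations.

\begin{thm}[{\cite[Theorem 1.1]{BLZ22}, \cite[Theorem 1.2]{LXZ22}}]
\label{thm-optimal}
A klt log Fano pair $(X,\Delta)$ with $\delta(X,\Delta)<1$ has a special test configuration with negative Futaki invariant whose central fiber $(X_0,\Delta_0)$ satisfies $\delta(X_0,\Delta_0)=\delta(X,\Delta)$.
\end{thm}

\begin{thm}[{=Theorem \ref{thm-main-test}}]
\label{thm-test}
Let $d\ge1$ be an integer, and let $M$ be the constant of Theorem \ref{thm-delta} for $C=d+1$. Let $(\mP^n,\Delta)$ be a klt pair with $\deg\Delta\le d$ and $n\ge2d+2$ which is not K-semistable. Then, for some $\ell\le M$, a one-parameter subgroup of $\operatorname{GL}(H^0(\mP^n,\cO(\ell)))$ induces a test configuration of $(\mP^n,\Delta)$ with negative Futaki invariant.
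\end{thm}

\begin{proof}
Let $H$ be a hyperplane. For $0\le c\le1$,
\[
(n+1-c\deg\Delta)\,\delta(\mP^n,c\Delta)=\inf_E\frac{A_{\mP^n}(E)-c\ord_E\Delta}{S_H(E)}.
\]
The right-hand side is continuous in $c$, since $\ord_E\Delta\le d(n+1)S_H(E)$ by \cite{BJ20}. We have $\delta(\mP^n)=1$ and $\delta(\mP^n,\Delta)<1$. So there is a rational number $c\in(0,1]$ with
\[
\frac n{n+1}\le\delta(\mP^n,c\Delta)<1.
\]

Let $(\cX,c\Delta_\cX)$ be the special test configuration given by Theorem \ref{thm-optimal} for $(\mP^n,c\Delta)$. Let $\cH$ be the closure of $H\times\mathbb G_m$. The central fiber $X_0$ is integral, so $K_\cX$ and $\Delta_\cX$ are $\Q$-linearly equivalent to multiples of $\cH$. The $\Q$-Cartier divisor $K_\cX+c\Delta_\cX$ is a nonzero such multiple. Hence $\cH$, $K_\cX$ and $\Delta_\cX$ are all $\Q$-Cartier, and $X_0$ is a $\Q$-Gorenstein limit of $\mP^n$. By Lemma \ref{lem-limit}, the divisor $H_0\coloneqq\cH|_{X_0}$ satisfies
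\[
-K_{X_0}\sim(n+1)H_0,\qquad h^0(X_0,H_0)=n+1,\qquad H_0^n=1.
\]
Removing the boundary does not decrease log discrepancies. Therefore
\[
(n+1)\,\delta(X_0)\ge(n+1-d)\,\delta(X_0,c\Delta_0)\ge\frac{n(n+1-d)}{n+1}\ge n-d.
\]
Thus \eqref{eq-hyp} holds with $C=d+1$. By Theorem \ref{thm-delta}, $\ell H_0$ is a very ample Cartier divisor for some $\ell\le M$.

As in the proof of Lemma \ref{lem-limit}, the sheaf $\cO_\cX(\ell\cH)$ restricts to $\cO_{X_0}(\ell H_0)$, and its direct image commutes with base change. So it is a relatively very ample line bundle. After choosing a $\mathbb G_m$-linearization, we see that $\cX$ is induced by a one-parameter subgroup of $\operatorname{GL}(H^0(\mP^n,\cO(\ell)))$.

Finally, the Futaki invariant of $(\cX,s\Delta_\cX;\ell\cH)$ is an affine function of $s$. It is non-negative at $s=0$, because $\mP^n$ is K-semistable, and it is negative at $s=c$. Hence it is negative at $s=1$.
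\end{proof}

\begin{rem}
\label{rem-hypersurface}
Let $D\subset\mP^n$ be a klt hypersurface of degree $d\le n$, and put $c\coloneqq\frac{(n+1)(d-1)}{nd}$. Then $D$ is K-semistable if and only if $(\mP^n,cD)$ is. Indeed, $\ord_D$ induces a special test configuration of $(\mP^n,cD)$ with vanishing Futaki invariant. Its central fiber is the projective cone over $(D,\cO_D(d))$, with coefficient $c$ at infinity. By \cite{BLX22} and \cite[Lemma 3.1]{LWX21}, the pair $(\mP^n,cD)$ is K-semistable exactly when this central fiber is. By \cite[Proposition 2.11]{LZ22}, this holds exactly when $D$ is K-semistable. Thus, for $n\ge2d+2$, Theorem \ref{thm-test} decides the K-semistability of $D$ by Veronese embeddings whose degree is bounded in terms of $d$ alone.
\end{rem}

\end{document}
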